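\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\osc}{osc}

\title{Factorization and one force--one solution in weak disorder for non-quadratic Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a lattice Hamilton--Jacobi equation on $\Z^d$ with a general uniformly convex nonlinearity, forced by independent Gaussian weights. There is no Cole--Hopf transformation and no partition function. We define weak disorder as tightness of the height around its linear growth. Under this condition alone, with no smallness assumption, the centered height converges, it satisfies a nonlinear factorization formula, and the one force--one solution principle holds. At almost every weak-disorder slope, the generalized polymer of Bakhtin and Khanin obeys a quenched central limit theorem. For $d\ge3$ we show that weak disorder does occur for all nonlinearities of sufficiently pinched curvature.
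\end{abstract}

\section{Introduction}

The randomly forced Hamilton--Jacobi equation
\begin{equation}\label{HJ}
\partial_t h=\tfrac12\Delta h+\mathcal H(\nabla h)+\beta\omega
\end{equation}
describes an interface whose local speed depends on its slope. Kardar, Parisi, and Zhang~\cite{KPZ} proposed $\mathcal H(p)=|p|^2/2$ as a representative of the whole family. For this Hamiltonian, $Z=e^h$ solves a linear equation and is the partition function of a directed polymer.

In dimension $d\ge3$, directed polymers have a weak-disorder regime, in which the normalized partition function has a positive limit. For small $\beta$, diffusivity was proved by Imbrie and Spencer~\cite{IS} and by Bolthausen~\cite{Bol}. Sinai~\cite{Sin} showed that the point-to-point partition function splits into contributions from its two ends, and Kifer~\cite{Kif} applied such a factorization to the Burgers equation. Hurth, Khanin, and Navarro Lameda~\cite{HKNa} recently proved the formula on sub-ballistic scales for the semidiscrete model at small $\beta$. They deduced that the stationary solution is unique and attracting~\cite{HKNb}, a property known as the \emph{one force--one solution principle}. In the full weak-disorder regime, diffusivity is due to Comets and Yoshida~\cite{CY}, and factorization to Junk~\cite{Jun} and Junk and Lacoin~\cite{JL}.

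All of this work uses the linear equation for $Z$. Bakhtin and Khanin~\cite[Conjectures 1 and 4]{BK} conjectured that the conclusions do not depend on it. They expect one force--one solution for every convex $\mathcal H$. They also expect the optimally controlled diffusion behind~\eqref{HJ}, which they call the \emph{generalized polymer}, to have a diffusive phase when $d\ge3$. On a torus the principle is known for convex Hamiltonians~\cite{GIKP}. On the whole space in $d\ge3$, the non-quadratic case was raised as a problem even for small $\beta$~\cite{GL}.

The purpose of this paper is to develop the weak-disorder theory without the Cole--Hopf transformation, and to do so in the entire regime. We work in discrete space and time, with a monotone growth rule as in~\cite{Cha21}. Our hypothesis on the rule is the lattice form of $a\le D^2\mathcal H\le b$, with arbitrary $0<a\le b$. We make no claim about strong disorder.

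The proofs rest on one observation. The endpoint of the polymer with flat initial data is independent of the earlier noise, so it sees a typical environment. By convexity, its relative entropy with respect to the position of any longer polymer is controlled by the lag of the mean height behind linear growth. In weak disorder this lag is bounded. Long polymers therefore visit every stationary set with positive frequency. Two solutions that differ on such a set would drift apart at a linear rate, which is impossible if they have the same slope.

Section~\ref{s:results} states the results, and Section~\ref{s:comp} contains the deterministic estimates. In Section~\ref{s:stat} we construct a stationary solution and an invariant density for the environment seen from its polymer. Section~\ref{s:key} proves a key lemma and the factorization formula. Sections~\ref{s:1f1s}, \ref{s:clt}, and~\ref{s:small} treat attraction, the central limit theorem, and the extent of the regime. The standard results that we use are stated in the appendix.

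\medskip
\noindent\textbf{Notation:} We write $\mu(f)=\sum_y\mu(y)f(y)$, and $\Ent(\mu|\mu')$ for relative entropy. The norms $\|\cdot\|_q$ are those of $\ell^q(\Z^d)$, and $|x|$ is the $\ell^1$-norm of $x$. The discrete gradient of a field is $\nabla f(x)=(f(x+e_i)-f(x))_{i\le d}$. Positive constants $c,C$ may change from line to line and do not depend on time variables.

\section{Setting and Main Results}\label{s:results}

Let $S=\{0,\pm e_1,\dots,\pm e_d\}$. A \emph{rule} is a $C^2$ function $\varphi:\R^S\to\R$ such that $\varphi(u+c)=\varphi(u)+c$ for constants $c$, and whose gradient $p(u)=(p_e(u))_{e\in S}$ has positive entries. Thus $p(u)$ is a probability vector. We assume throughout that, for some $0<a\le b<\infty$,
\begin{equation}\label{hyp}
a\Var_{p(u)}(f)\le D^2\varphi(u)[f,f]\le b\Var_{p(u)}(f),\qquad u,f\in\R^S.
\end{equation}
The case $a=b$ is the classical polymer, $\varphi(u)=a^{-1}\log\sum_eq_e\exp(au_e)$. For other examples, take a positive probability vector $q$ and a function $U$ with $U'>0$ and $a\le U''/U'\le b$, such as $U(r)=e^{ar}+e^{br}$. Define $\varphi$ by $\sum_eq_eU(u_e-\varphi(u))=U(0)$. Differentiating twice gives~\eqref{hyp}.

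Let $\omega_n(x)$, $n\in\Z$, $x\in\Z^d$, be independent standard Gaussians, and let $\beta>0$. We consider the equation
\begin{equation}\label{eq}
h_{n+1}(x)=\varphi\big(h_n(x+\cdot)\big)+\beta\omega_{n+1}(x).
\end{equation}
Write $\Phi_{k,n}f$ for the solution at time $n$ with data $f$ at time $k$. The \emph{generalized polymer} of a solution $h$, started at $(n,x)$, is the Markov chain that runs backward in time from $X_n=x$ and has $X_k=X_{k+1}+e$ with probability $p_e(h_k(X_{k+1}+\cdot))$. Put
$$
(\theta_{n,x}\omega)_k(y)=\omega_{n+k}(x+y),\quad \F_n=\sigma(\omega_k:k\le n),\quad \G_n=\sigma(\omega_k:-n<k\le0).
$$
For flat data, define
$$
H_n=(\Phi_{-n,0}0)(0),\qquad v=\lim_{n\to\infty}\frac{\E H_n}{n},\qquad W_n=H_n-nv,\qquad D_n=-\E W_n.
$$
The limit exists and $D_n\ge0$; see~\eqref{speed}. Let $\nu_n$ be the law of the endpoint $X_{-n}$ for the polymer of this solution started at $(0,0)$.

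We say that \emph{weak disorder} holds if $(W_n)$ is tight. Theorems~\ref{t:lim}--\ref{t:1f1s} are stated for slope zero. They cover every slope $\xi\in\R^d$, since $h_n(x)-\xi\cdot x$ solves~\eqref{eq} for the rule $\varphi^\xi(u)=\varphi((u_e+\xi\cdot e)_{e\in S})$, which again satisfies~\eqref{hyp}.

\subsection{Convergence to the limiting height}

\begin{theorem}\label{t:lim}
The following are equivalent:
\begin{enumerate}
\item[(i)] weak disorder holds;
\item[(ii)] $\sup_nD_n<\infty$;
\item[(iii)] $W_n$ converges to a limit $W_\infty$ in $L^q$ for every $q<\infty$.
\end{enumerate}
In this case $\E e^{aW_n}\le1$ and $\Pp(W_n<-u)\le Ce^{-u^2/C}$ for all $n\le\infty$ and $u>0$.
\end{theorem}

For $a=b$, the theorem and~\eqref{speed} show that our definition agrees with the usual one, positivity of the limit of Bolthausen's martingale. In weak disorder,
$$
\bar h_n(x)=nv+W_\infty\circ\theta_{n,x}
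$$
solves~\eqref{eq} for all $n\in\Z$. Let $\mu_n$ be the law of $X_{-n}$ for its polymer started at $(0,0)$.

\subsection{Factorization formula}

\begin{theorem}\label{t:fact}
Assume weak disorder.
\begin{enumerate}
\item Let $\zeta$ be a stationary mixing field on $\Z^d$, independent of $\omega$, with $\E e^{b\zeta(0)}<\infty$. There is a constant $c_\zeta$ such that
$$
\Phi_{-n,0}\zeta(0)=nv+W_\infty+c_\zeta+\delta_n,\qquad \delta_n\to0\ \text{in probability}.
$$
Moreover, $a^{-1}\log\E e^{a\zeta(0)}\le c_\zeta\le b^{-1}\log\E e^{b\zeta(0)}$.
\item There is an $\F_0$-measurable $m>0$ with $\E m=1$ such that, for every bounded $\F_0$-measurable $f$,
$$
\sum_y\mu_n(y)\,f\circ\theta_{-n,y}\to\E[mf]\quad\text{in probability}.
$$
\end{enumerate}
\end{theorem}

For $a=b=1$ one has $m=e^{W_\infty}$, and both statements are forms of Sinai's formula summed over the endpoint. We do not obtain a formula for an individual endpoint.

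\subsection{One force--one solution}

Call a random field $f$ \emph{admissible} if $\sigma(f)\vee\F_0$ is independent of $(\omega_n)_{n\ge1}$ and $L^{-1}\max_{|x|\le L}|f(x)|\to0$ in probability. The next theorem is our main result. For the model~\eqref{eq}, it proves the uniqueness conjectured in~\cite{BK} at every weak-disorder slope.

\begin{theorem}\label{t:1f1s}
Assume weak disorder.
\begin{enumerate}
\item For every $K$, $\ \sup_{\|f\|_\infty\le K}|\nabla\Phi_{-n,0}f(0)-\nabla\bar h_0(0)|\to0$ in probability.
\item For every admissible $f$ and all $R,\eps>0$,
$$
\lim_{N\to\infty}\frac1{N^{d+1}}\sum_{0\le n<N}\ \sum_{|x|\le RN}\Pp\big(|\nabla\Phi_{0,n}f(x)-\nabla\bar h_n(x)|>\eps\big)=0.
$$
\item Let $(h_n)_{n\in\Z}$ solve~\eqref{eq}, possibly on a larger probability space. If $(\nabla h,\omega)$ is stationary in space and time and $h_0-h_0(0)$ is admissible, then $h-\bar h$ is almost surely constant in space and time.
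\end{enumerate}
\end{theorem}

The growth condition cannot be relaxed, since linear data change the slope.

\subsection{Diffusive behavior}

Write $v(\xi)$, $W_n(\xi)$, and $\nu^\xi_n$ for the objects attached to $\varphi^\xi$. The convex function $v$ is the effective Hamiltonian. Let $\mathcal W$ be the set of slopes at which weak disorder holds.

\begin{theorem}\label{t:clt}
For Lebesgue-almost every $\xi\in\mathcal W$ there are nonrandom matrices $\Sigma_n$ with $b^{-1}D^2v(\xi)\le\Sigma_n\le a^{-1}D^2v(\xi)$ such that, for every bounded Lipschitz $g$,
$$
\sum_y\nu_n^\xi(y)\,g\Big(\frac{y-n\nabla v(\xi)}{\sqrt n}\Big)-\int g\,d\mathcal N(0,\Sigma_n)\to0\quad\text{in probability}.
$$
\end{theorem}

We do not prove that $\Sigma_n$ converges, and we prove that it is nondegenerate only in the setting of Theorem~\ref{t:small}(1).

\subsection{Extent of the weak-disorder regime}

\begin{theorem}\label{t:small}
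\begin{enumerate}
\item For $d\ge3$ there is $\eps_d>0$ with the following property. If $a\ge(1-\eps_d)b$ and $R<\infty$, then for all small $\beta$ the set $\mathcal W$ contains $\{|\xi|\le R\}$, and $v$ is uniformly convex on this ball.
\item If $a^2\beta^2>8\log(2d+1)$, then $\mathcal W$ is empty. If $d\le2$, then $\mathcal W$ has measure zero.
\end{enumerate}
\end{theorem}

The ratio $b/a$ is restricted only here. For $a<b$ we do not know whether the values of $\beta$ with weak disorder form an interval.

\section{Comparison Estimates for Two Solutions}\label{s:comp}

Fix $k\le n$ and $x$, and put $F(f)=\Phi_{k,n}f(x)$. For data $f$ and $f'$, let $\mu$ and $\mu'$ be the laws of $X_k$ for the two polymers started at $(n,x)$. Set $g=f'-f$ and $\Gamma=F(f')-F(f)$. The function $F$ is convex and nondecreasing in $(f,\omega)$. By the chain rule, $\partial F/\partial f(y)=\mu(y)$. Likewise, for $k<j\le n$, the derivative $\partial F/\partial\omega_j(y)$ is $\beta$ times the probability that $X_j=y$.

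\begin{lemma}\label{l:comp}
One has $0\le D^2F(f)[g,g]\le b\,\mu(g^2)$ and, for every $A\subset\Z^d$,
\begin{gather}
\mu(g)\le\tfrac1a\log\mu(e^{ag})\le\Gamma\le\tfrac1b\log\mu(e^{bg}),\label{sand}\\
\big(e^{-a\Gamma}\mu(\one_Ae^{ag})\big)^{b/a}\le\mu'(A)\le\big(e^{-b\Gamma}\mu(\one_Ae^{bg})\big)^{a/b},\label{sets}\\
\Ent(\mu|\mu')\le b\,(\Gamma-\mu(g)).\label{ent}
\end{gather}
\end{lemma}

\begin{proof}
We use the exponential substitution that is standard for equations of quadratic growth. The map $Z\mapsto\exp(\lambda\varphi(\lambda^{-1}\log Z))$ is increasing and homogeneous of degree one. Its second derivative in the direction $(Z_e\chi_e)_e$ is
$$
\lambda^{-1}e^{\lambda\varphi}\big(D^2\varphi[\chi,\chi]-\lambda\Var_p\chi\big).
$$
So it is convex for $\lambda=a$ and concave for $\lambda=b$. These properties survive composition and multiplication by positive weights, and hence hold for $F$. The same computation for $F$ gives the Hessian bound. The tangent-plane inequalities at $Z=e^{\lambda f}$, together with Jensen's inequality, give~\eqref{sand}.

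For~\eqref{sets}, use~\eqref{sand} to compare $f'-t\one_{A^c}$ both with $f$ and with $f'$, and let $t\to\infty$. For~\eqref{ent}, put $\chi=b^{-1}\log(\mu/\mu')$ on the common support. By~\eqref{sand} and convexity,
\[
F(f')\ge F(f'+\chi)\ge F(f)+\mu(g)+\mu(\chi).\qedhere
\]
\end{proof}

Let $p_*(u)=\min_ep_e(u)$. For a single step, \eqref{sand} implies
\begin{equation}\label{breg}
\varphi(u+g)-\varphi(u)-p(u)\cdot g\ \ge\ c\,p_*(u)\,\frac{(\osc g)^2}{1+\osc g}.
\end{equation}
Indeed, expand the exponential if $\osc g\le1$, and otherwise use convexity along the ray through $g$. We also recall that, for probability measures $\pi,\pi'$,
\begin{equation}\label{entset}
\pi'(A)\ge\exp\big(-(\Ent(\pi|\pi')+\log2)/\pi(A)\big).
\end{equation}

The pair $(H_n,\nu_n)$ is $\G_n$-measurable, hence independent of $\F_{-n}$. Apply~\eqref{sand} with $f=0$ and $f'=\Phi_{-n-k,-n}0$. This shows that $\E H_n$ is superadditive and $\log\E e^{bH_n}$ is subadditive. Therefore $v$ exists, and
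\begin{equation}\label{speed}
\E H_n\le nv\le b^{-1}\log\E e^{bH_n}.
\end{equation}

\section{Construction of a Stationary Solution}\label{s:stat}

In Sections~\ref{s:stat}--\ref{s:1f1s} we assume that $D:=\sup_nD_n<\infty$. Subtracting a constant from $\varphi$, we also assume $v=0$.

For $n\le N$, let $\mu_n^N$ be the law of $X_{-n}$ for the polymer from $(0,0)$ with flat data at time $-N$. By~\eqref{ent} and the independence of $\nu_n$ and $\F_{-n}$,
\begin{equation}\label{main}
\E\Ent(\nu_n|\mu_n^N)+\log 2\le b(D_n+D_{N-n}-D_N)+\log2\le L:=2bD+1.
\end{equation}
Apply~\eqref{entset} to the measures $\Pp(d\omega)\nu_n(dy)$ and $\Pp(d\omega)\mu_n^N(dy)$. For every random set $A$ we get
\begin{equation}\label{visit}
\E\mu_n^N(A)\ge\exp\big(-L/\E\nu_n(A)\big).
\end{equation}

\subsection{Delocalization and moment bounds}

The first lemma uses the averaging argument of Benjamini, Kalai, and Schramm~\cite{BKS}, which was applied to growth models in~\cite{Cha21}.

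\begin{lemma}\label{l:super}
$\Var W_N=o(N)$.
\end{lemma}

\begin{proof}
Let $h=\Phi_{-N,0}0$. By~\eqref{sand}, $\varphi(u)\ge\max u-C$. Hence
$$
\E\big[\max\nolimits_Sh-h(0)\big]\le C+D_N-D_{N+1}\le C.
$$
The increments of $h$ are centered, so $\E|\nabla h(0)|\le C$. Let $Y$ be the average of $h$ over a fixed box $\Lambda$. Then $Y-W_N$ is bounded in $L^1$. It is $O(\sqrt N)$ in $L^4$ by Gaussian concentration, and hence $O(N^{1/3})$ in $L^2$.

The derivative of $Y$ with respect to the weight at a space-time site $z$ is $\beta\tau(z)$, where $0\le\tau\le1$ and $\sum_z\tau(z)=N$. Translation invariance gives $\E\tau(z)\le|\Lambda|^{-1}$. For each $z$, therefore, either $\E\tau(z)^2\le|\Lambda|^{-1/2}\E\tau(z)$ or $\E\tau(z)^2\ge|\Lambda|^{1/2}(\E\tau(z))^2$. Talagrand's inequality (A2) yields $\Var Y\le CN/\log|\Lambda|$, with $C$ independent of $\Lambda$. Now let $N\to\infty$ and then $|\Lambda|\to\infty$.
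\end{proof}

\begin{lemma}\label{l:mom}
For all $n$ and $u>0$, one has $\E e^{aW_n}\le1$ and $\Pp(W_n<-u)\le Ce^{-u^2/C}$. If $Y_n$ is independent of $\nu_n$ and has the law of a fixed integrable stationary mixing field $Y$, then
\begin{equation}\label{lln}
\nu_n(Y_n)\to\E Y(0)\quad\text{in }L^1.
\end{equation}
\end{lemma}

\begin{proof}
Put $\rho_n=\E[\mu_n^N|\G_n]$. Reveal the noise one layer at a time and use the lower bound in (A1). This gives
\begin{equation}\label{varlow}
\Var W_N\ge\beta^2\sum_{n<N}\E\|\rho_n\|_2^2.
\end{equation}
By convexity of entropy, \eqref{main} also holds with $\rho_n$ in place of $\mu_n^N$. Fix $\delta>0$ and let $q_n=\Pp(\max\nu_n\ge\delta)$. With probability at least $q_n/2$, we have both $\max\nu_n\ge\delta$ and $\Ent(\nu_n|\rho_n)+\log2\le2L/q_n$. By~\eqref{entset},
\begin{equation}\label{atoms}
\Var W_N\ge\frac{\beta^2}2\sum_{n<N}q_n\exp\Big(-\frac{4L}{\delta q_n}\Big).
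\end{equation}
Lemma~\ref{l:super} now shows that $\E\max\nu_n\to0$ along a set of density one. Along any such sequence~\eqref{lln} holds. For bounded $Y$ this follows by computing the variance, and the general case follows by truncation.

Fix $k$ and let $g=\Phi_{-n-k,-n}0$. By~\eqref{sand},
$$
D_n-D_{n+k}\ge a^{-1}\E\log\nu_n(e^{ag})\ge-D_k.
$$
The logarithm is at least $a\nu_n(g)$, which is bounded in $L^2$. So along a set of density one, the lower limit of the middle term is at least $a^{-1}\log\E e^{aW_k}$. The Ces\`aro means of the left side tend to zero. Thus $\E e^{aW_k}\le1$.

In particular, $(W_n)$ is bounded in $L^1$. By (A3), $W_n$ has the law of $T_n(Z)$, with $Z$ standard Gaussian and $T_n$ convex and nondecreasing. The quantiles $T_n(0)$ and $T_n(1)$ are bounded, so $T_n(-s)\ge-C(1+s)$ for $s\ge0$. This gives the lower tail, as in~\cite{PV}. Hence $\Var W_N$ is bounded, \eqref{atoms} forces $q_n\to0$, and~\eqref{lln} holds along the full sequence.
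\end{proof}

\subsection{The solution and its invariant density}

Let $\overline W$ be a weak limit point in $L^2$ of the averages $J^{-1}\sum_{j<J}W_j$. It is $\F_0$-measurable. For now we set $\bar h_n(x)=\overline W\circ\theta_{n,x}$. We shall see that $\overline W=W_\infty$.

\begin{lemma}
The field $\bar h$ solves~\eqref{eq}.
\end{lemma}

\begin{proof}
We have $W_{j+1}=\varphi(W_j\circ\theta_{-1,\cdot})+\beta\omega_0(0)$, and $\varphi$ is a countable supremum of affine functions. Passing to the weak limit in each affine inequality gives
$$
r:=\overline W-\varphi(\overline W\circ\theta_{-1,\cdot})-\beta\omega_0(0)\ge0.
$$
Put $r_n(y)=r\circ\theta_{n,y}$. Compare $\bar h$ with the solution that is flat at time $-N$. Using convexity at each step of the polymer of that solution, we find
$$
\overline W-W_N-\nu_N(\bar h_{-N})\ge\sum_{n<N}\mu_n^N(r_{-n}).
$$
The left side has mean $D_N\le D$. If $q=\Pp(r>\delta)$ were positive for some $\delta>0$, then by~\eqref{visit} each summand would have mean at least $\delta e^{-L/q}$. Hence $r=0$.
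\end{proof}

Let $\Pi_k(x,x+e)=p_e(\bar h_k(x+\cdot))$ and $\Pi_{k,n}=\Pi_{n-1}\cdots\Pi_k$. Thus $\mu_n=\Pi_{-n,0}(0,\cdot)$. On $L^\infty(\F_0)$ define
$$
\Pi f=\sum_e\Pi_{-1}(0,e)\,f\circ\theta_{-1,e},\qquad\text{so that}\qquad\Pi^nf=\sum_y\mu_n(y)\,f\circ\theta_{-n,y}.
$$

\begin{lemma}
There is an $\F_0$-measurable $m>0$ with $\E m=1$ and $\E[m\,\Pi f]=\E[mf]$ for all $f\in L^\infty(\F_0)$. Equivalently, $m_k(x)=m\circ\theta_{k,x}$ satisfies
\begin{equation}\label{inv}
m_k(y)=\sum_x\E[m_{k+1}(x)|\F_k]\,\Pi_k(x,y).
\end{equation}
\end{lemma}

\begin{proof}
The right side of~\eqref{inv} at $(k,y)=(0,0)$ defines a positive contraction of $L^1(\F_0)$ whose adjoint is $\Pi$. By~\eqref{ent}, $\E\Ent(\nu_n|\mu_n)\le bD_n$, so~\eqref{visit} holds for $\mu_n$ too. Hence $\E\,\Pi^n\one_A\ge e^{-L/\Pp(A)}$ for all $n$ and $A\in\F_0$. Neveu's theorem (A4) provides $m$.
\end{proof}

\section{Proof of Theorems~\ref{t:lim} and~\ref{t:fact}}\label{s:key}

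Let $\zeta$ be a stationary mixing field independent of $\omega$. Call a field \emph{homogeneous at time $k$} if it is a function of $\zeta$ and $(\omega_j)_{j\le k}$ that commutes with spatial shifts. Such a field is mixing. If it is bounded, put $\langle f\rangle_k=\E[m_k(0)f(0)]$. By~\eqref{inv}, $\langle\Pi_{k,n}f\rangle_n=\langle f\rangle_k$.

\begin{lemma}[Key Lemma]\label{l:key}
For $k\ge0$, let $f_k$ be homogeneous at time $k$, with $0\le f_k\le1$ and $f_{k+1}\ge\Pi_kf_k$. Then $f_k(0)$ converges in probability to the constant $\sup_k\langle f_k\rangle_k$.
\end{lemma}

\begin{proof}
The sequence $\langle f_k\rangle_k$ is nondecreasing. The function $\chi(t)=2t-t^2$ increases on $[0,1]$, so for $n\ge k$,
$$
\chi(f_n)\ge\Pi_{k,n}\chi(f_k)+V_{k,n},\qquad V_{k,n}:=\Pi_{k,n}(f_k^2)-(\Pi_{k,n}f_k)^2.
$$
Thus $\langle\chi(f_k)\rangle_k$ increases to a limit, and
\begin{equation}\label{Vsmall}
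\lim_{k\to\infty}\ \sup_{n\ge k}\ \langle V_{k,n}\rangle_n=0.
\end{equation}

Next, let $\one_A$ be homogeneous at time $k$, with $\Pp(0\in A)\ge\delta$. Shift time so that $n$ becomes $0$, and put $j=n-k$. Apply~\eqref{sets} with $f=0$ and $f'=\bar h_{-j}$:
$$
\mu_j(A)\ge e^{-b(\overline W-W_j)}\,\nu_j\big(\one_Ae^{a\bar h_{-j}}\big)^{b/a}.
$$
The variables $\overline W-W_j$ are tight under $\Pp$, hence also under $m\Pp$. By~\eqref{lln}, the last factor converges in probability as $j\to\infty$, and its limit is bounded below in terms of $\delta$ only. So there is $c_\delta>0$, independent of $k$ and $A$, such that
\begin{equation}\label{quenched}
\liminf_{n\to\infty}\big\langle\one\{\Pi_{k,n}\one_A\ge c_\delta\}\big\rangle_n\ge3/4.
\end{equation}

Suppose that the laws of $f_k(0)$ have a limit point that is not a point mass. Then there are $t$ and $\delta>0$ such that, for infinitely many $k$, both $\{f_k(0)\le t\}$ and $\{f_k(0)\ge t+\delta\}$ have probability at least $\delta$. Apply~\eqref{quenched} to the two corresponding sets. It gives $\liminf_n\langle V_{k,n}\rangle_n\ge c_\delta^2\delta^2/2$ for these $k$, contradicting~\eqref{Vsmall}. So all limit points are point masses. Since $m_k(0)$ has a fixed integrable law, they are located at $\lim_k\langle f_k\rangle_k$.
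\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:lim} and~\ref{t:fact}]
Clearly (iii) implies (i). By (A3) and Jensen's inequality, the mean of $W_n$ is at least its median. So (i) implies (ii).

Assume (ii), and let $\E e^{b\zeta(0)}<\infty$. By~\eqref{sand},
\begin{equation}\label{zeta}
a^{-1}\log\nu_n(e^{a\zeta})\le\Phi_{-n,0}\zeta(0)-W_n\le b^{-1}\log\nu_n(e^{b\zeta}).
\end{equation}
Put $g_k=\Phi_{0,k}\zeta-\bar h_k$. By~\eqref{sand} again, $e^{ag_{k+1}}\ge\Pi_ke^{ag_k}$. The Key Lemma therefore applies to $f_k=\min\{e^{a(g_k-K)},1\}$, and the limit is at least $\langle f_0\rangle_0>0$. By~\eqref{zeta}, the positive parts of $g_k(0)$ are tight, so the limit is less than $1$ for large $K$. Hence $g_k(0)$ converges in probability to a finite constant $c_\zeta$. After a time shift, this says that $\Phi_{-n,0}\zeta(0)\to\overline W+c_\zeta$ in probability.

For $\zeta=0$, Lemma~\ref{l:mom} upgrades this to convergence in every $L^q$, and the definition of $\overline W$ gives $c_0=0$. This proves Theorem~\ref{t:lim}, with $W_\infty=\overline W$. The bounds on $c_\zeta$ follow from~\eqref{zeta} and~\eqref{lln}. For Theorem~\ref{t:fact}(2), assume $0\le f\le1$ and apply the Key Lemma to $f_k=\Pi_{0,k}f_0$, where $f_0(y)=f\circ\theta_{0,y}$.
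\end{proof}

\section{Proof of Theorem~\ref{t:1f1s}}\label{s:1f1s}

\subsection{Proof of Part 1: Bounded data}

We begin with the entropy argument of Kaimanovich and Vershik~\cite{KV}. Let $s_n\le d\log(2n+1)$ be the Shannon entropy of $\mu_n$. The measure $\mu_{n+1}$ is the mixture of the laws $\mu_n^{(e)}=\Pi_{-n-1,-1}(e,\cdot)$ with weights $\Pi_{-1}(0,e)$. Pinsker's inequality gives
$$
s_{n+1}-\Pi s_n\ge c\,\min_e\Pi_{-1}(0,e)\ \max_e\|\mu_n^{(e)}-\mu_n^{(0)}\|_1^2.
$$
The expectations of the left side under $m\Pp$ telescope, and the distances on the right decrease in $n$. So these distances tend to zero. By stationarity, almost surely,
\begin{equation}\label{merge}
\lim_{k\to-\infty}\|\Pi_{k,n}(x,\cdot)-\Pi_{k,n}(x',\cdot)\|_1=0\quad\text{for all }n,x,x'.
\end{equation}

Fix such an $\omega$, and let $\bar h+g$ be a solution for all times, with $g$ bounded. Along the polymer of $\bar h$, the process $g_k(X_k)$ is a bounded supermartingale as $k$ decreases. Let $Y$ be its limit. The mean of $Y$, as a function of the starting point, is bounded and harmonic, so it is constant by~\eqref{merge}. Martingale convergence shows that $Y$ equals this constant. Letting $k\to-\infty$ in~\eqref{sand}, we see that $g$ equals it too.

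Every sequence $n\to\infty$ has a subsequence along which, almost surely, $\Phi_{-n,k}0(x)\to\bar h_k(x)$ for all $k,x$. Let $\|f_n\|_\infty\le K$. Along this subsequence, any pointwise limit of $\Phi_{-n,\cdot}f_n$ is a solution within $K$ of $\bar h$, so its gradient is $\nabla\bar h$. This proves Part 1.

\subsection{Proof of Parts 2 and 3: Sublinear data}

Fix $\delta>0$ and let $\Lambda=\{|x|\le RN\}$. Let $g_0$ be $f-\bar h_0$ truncated to $[-\delta N,\delta N]$, and put $g_n=\Phi_{0,n}(\bar h_0+g_0)-\bar h_n$. Then $|g_n|\le\delta N$. Since $W_\infty$ has all moments, the truncation does not affect the sites $|x|\le(R+1)N+1$, with probability tending to one. It is therefore enough to treat $g$.

Write $g_{n+1}=\Pi_ng_n+B_n$. Multiply by $m_{n+1}(x)$, take expectations, and sum over $x\in\Lambda$ and $n<N$. By admissibility, \eqref{inv} remains true with $\sigma(f)\vee\F_k$ in place of $\F_k$, for $k\ge0$. So the sum telescopes, up to $O(N^d)$ boundary terms, each of size at most $\delta N$. Hence
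$$
\sum_{n<N}\sum_{x\in\Lambda}\E[m_{n+1}(x)B_n(x)]\le C\delta N^{d+1}.
$$
By~\eqref{breg}, $B_n\ge0$. On the event $|\nabla g_n(x)|>\eps$, the same bound gives $m_{n+1}(x)B_n(x)\ge c_\eps\,\gamma\circ\theta_{n,x}$, where $\gamma=m_1(0)\min_e\Pi_0(0,e)>0$. For any $t>0$, the upper limit in Part 2 is thus at most $C\Pp(\gamma<t)+C\delta/(c_\eps t)$. Let $\delta\to0$ and then $t\to0$.

In Part 3, the probabilities in Part 2 do not depend on $(n,x)$, so they vanish. Hence $\nabla h=\nabla\bar h$, and~\eqref{eq} shows that $h-\bar h$ is also constant in time. \qed

\section{Proof of Theorem~\ref{t:clt}}\label{s:clt}

The maps $\xi\mapsto W_n(\xi)\in L^2$ are continuous and converge on $\mathcal W$. By Egorov's theorem, almost all of $\mathcal W$ is covered by countably many compact sets on which the convergence is uniform. Let $\xi$ be a density point of one such set $E$. By Alexandrov's theorem, we may assume that $v$ has a second-order expansion at $\xi$. Replacing $\varphi$ by $\varphi^\xi-v(\xi)$, we assume $\xi=0$ and $v(0)=0$. Put $V=\nabla v(0)$ and $M=D^2v(0)$.

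\subsection{Gaussian bounds}

Let $\pi_n$ be the image of $\nu_n$ under $y\mapsto(y-nV)/\sqrt n$. Let $\mathcal K$ be the compact set of probability measures $\pi$ on $\R^d$ with
$$
e^{\eta\cdot M\eta/(2b)}\le\int e^{\eta\cdot y}\,\pi(dy)\le e^{\eta\cdot M\eta/(2a)},\qquad\eta\in\R^d.
$$
Its members are centered, have covariance between $M/b$ and $M/a$, and have uniformly bounded third moments. We claim that, in the bounded Lipschitz metric,
\begin{equation}\label{K}
\operatorname{dist}(\pi_n,\mathcal K)\to0\quad\text{in probability}.
\end{equation}
Given $\eta$, choose $\eta_n\to\eta$ with $\eta_n/\sqrt n\in E$. Then $W_n(\eta_n/\sqrt n)-W_n(0)\to0$ in $L^2$. Apply~\eqref{sand} with $f=0$ and $f'(y)=\eta_n\cdot y/\sqrt n$:
$$
\tfrac1a\log\int e^{a\eta_n\cdot y}\,\pi_n(dy)\le\tfrac12\eta\cdot M\eta+o(1)\le\tfrac1b\log\int e^{b\eta_n\cdot y}\,\pi_n(dy).
$$
Here $o(1)\to0$ in probability. Every subsequence has a further one along which this holds almost surely for all rational $\eta$. Along it, all exponential moments of $\pi_n$ are bounded and every limit point lies in $\mathcal K$. This proves~\eqref{K}.

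\subsection{Cutting the polymer into independent pieces}

We first prove an analogue of the total variation estimate of Comets and Yoshida~\cite{CY}:
\begin{equation}\label{TV}
\lim_{k\to\infty}\ \sup_n\ \E\|\mu_n-\mu_n^{n+k}\|_1=0.
\end{equation}
Let $g(y)=(W_k-W_\infty)\circ\theta_{-n,y}$, $\|f\|_\infty\le1$, and $0<s<1$. Use~\eqref{sand} to compare the data $\bar h_{-n}+g+sf$ with $\bar h_{-n}$ and with $\bar h_{-n}+g$. With Hoeffding's lemma, this gives
$$
\tfrac1a\log\mu_n(e^{a(g+sf)})\le W_{n+k}-W_\infty+s\mu_n^{n+k}(f)+bs^2/2.
$$
When $\mu_n(|g|\wedge1)$ is small, the left side is at least $s\mu_n(f)-C\mu_n(|g|\wedge1)$. Moreover,
$$
\E[m\,\mu_n(|g|\wedge1)]=\E[m(|W_k-W_\infty|\wedge1)]\to0.
$$
Take the supremum over $f$, let $k\to\infty$, and then let $s\to0$. This proves~\eqref{TV}.

For $t\in\R^d$, put $\chi_n=\sum_y\mu_n(y)e^{it\cdot(y-nV)}$. Both $\chi_n$ and $\Pi\chi_n$ lie within $C|t|$ of $\chi_{n+1}$. By invariance of $m$,
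$$
\E\big[m(\Pi|\chi_n|^2-|\Pi\chi_n|^2)\big]\le C|t|.
$$
The inner expression is a variance over the sites of $S$, with positive weights. Hence, for each fixed $x$, $\sup_n\E|\chi_n\circ\theta_{0,x}-\chi_n|\to0$ as $t\to0$.

By~\eqref{TV}, samples from $\mu_\ell$ and $\nu_\ell$ can be coupled within distance $2k$, except with an averaged probability that tends to zero as $k\to\infty$, uniformly in $\ell$. Recall also that $\nu_\ell$ is independent of $\F_{-\ell}$. The Markov property of the polymer now gives
\begin{equation}\label{cut}
\lim_{t\to0}\ \sup_{\ell,n}\ \E\Big|\chi_{\ell+n}-\sum_y\nu_\ell(y)e^{it\cdot(y-\ell V)}\,\chi_n\circ\theta_{-\ell,y}\Big|=0.
\end{equation}

\subsection{Conclusion}

Fix $\eta$ and an integer $J$, and take $t=\eta/\sqrt n$ and $\ell=\lfloor n/J\rfloor$. Given $\omega$, let $Y_0=0,Y_1,\dots,Y_J$ be the Markov chain for which $Y_{j+1}-Y_j$ has law $\nu_\ell\circ\theta_{-j\ell,Y_j}$. Denote its expectation by $\mathrm E_Y$. Use~\eqref{cut} once to compare the characteristic function $\hat\pi_n(\eta)$ with $\chi_n$, and then $J$ times to expand $\chi_{J\ell}$. As $|\chi_n-\chi_{J\ell}|\le CJ|t|$, we get
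$$
\hat\pi_n(\eta)-\mathrm E_Ye^{it\cdot(Y_J-J\ell V)}\to0\quad\text{in }L^1.
$$

Under $\E\,\mathrm E_Y$, the measures $\pi^{(j)}=\pi_\ell\circ\theta_{-j\ell,Y_j}$ are independent copies of $\pi_\ell$. Let $\Sigma^{(j)}$ be the covariance of a measurably chosen nearest point of $\mathcal K$, and let $\overline\Sigma_\ell$ be its mean. By~\eqref{K},
$$
\hat\pi^{(j)}(t\sqrt\ell)\,e^{\eta\cdot\Sigma^{(j)}\eta/(2J)}=1+O(J^{-3/2})+o(1),
$$
where $o(1)\to0$ in mean as $n\to\infty$. Given $\omega$, the matrix $\Sigma^{(j)}$ is a function of $Y_j$, and it is at most $M/a$. Successive conditioning therefore gives
$$
\mathrm E_Y\exp\Big(it\cdot(Y_J-J\ell V)+\frac1{2J}\sum_{j<J}\eta\cdot\Sigma^{(j)}\eta\Big)=1+O(J^{-1/2})+o(1).
$$
The average of the $\Sigma^{(j)}$ is within $O(J^{-1/2})$ of $\overline\Sigma_\ell$ in mean. Hence
$$
\limsup_{n\to\infty}\E\big|\hat\pi_n(\eta)-e^{-\eta\cdot\overline\Sigma_\ell\eta/2}\big|\le C_\eta J^{-1/2}.
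$$
Let $J=J_n\to\infty$ so slowly that this expectation tends to zero for every rational $\eta$, and put $\Sigma_n=\overline\Sigma_{\lfloor n/J_n\rfloor}$. Together with the tightness in~\eqref{K}, this proves the theorem. \qed

\section{Proof of Theorem~\ref{t:small}}\label{s:small}

\subsection{Proof of Part 1: Weak noise}

Let $\eps=\eps_d\le1/16$ be a small number, fixed below. Decreasing $a$, we may assume $a=(1-\eps)b$. Put $\kappa=b/\eps$. The constants in this subsection depend only on $d$, $b$, and a lower bound for $p_*(0)$. They are therefore uniform over bounded sets of slopes, and we may take $\xi=0$.

Let $h_n=\Phi_{0,n}0$ and $\tilde h_n=h_n-\E H_n$. Define $\Pi_n$ and $\Pi_{k,n}$ as before, now with $h$ in place of $\bar h$. Put $G_{s,n}(x)=\Pi_{s,n}(x,0)$. For a constant $K\ge1$ chosen below and all small $\beta\le1/(5K)$, we prove by induction that
\begin{equation}\label{ind}
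\E e^{\kappa|\tilde h_n(0)|}\le2,\qquad\E\|G_{s,n}\|_2^2\le K(n-s+1)^{-5/4}\quad(1\le s\le n).
\end{equation}
By~\eqref{speed}, the first bound implies $\sup_nD_n<\infty$. By (A1) and translation invariance, the second implies $\Var H_n\le5K\beta^2\le\beta$. The case $n=0$ is trivial. Assume~\eqref{ind} for all $n<N$.

\subsubsection{Exponential moments}

Realize $\omega_{-k}(y)$ as the increment over $[k,k+1]$ of a Brownian motion $B^y$, these being independent. Let $(\G_t)$ now denote their filtration. For $t\in[k,k+1]$ with $k<N$, write $H_N=\Phi_{-k,0}(f+g)(0)$ plus a constant, where
$$
f(y)=\beta(B_t^y-B_k^y),\qquad g(y)=\varphi(u(y+\cdot))-\varphi(0)+\beta(B^y_{k+1}-B^y_t),
$$
and $u=\Phi_{-N,-k-1}0-\E H_{N-k-1}$. The field $g$ is independent of $\G_t$. By~\eqref{sand}, Cauchy--Schwarz, and the induction hypothesis,
$$
\Var(H_N|\G_t)\le b^{-2}\,\E\big(e^{b|g(0)|}-1\big)^2\le C(\E g(0)^2)^{1/2}\le C\sqrt\beta.
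$$
For small $\beta$, the John--Nirenberg inequality (A5) gives the first bound in~\eqref{ind} for $n=N$.

\subsubsection{Weights}

For $n\le N$, put
$$
w_n(y)=\E\Big[\sum_x\Pi_{n,N}(x,y)\,\Big|\,\F_n\Big].
$$
For $n<N$, put $\bar w_n=\E[w_{n+1}|\F_n]$. Then $w_N=1$ and $w_n=\bar w_n\Pi_n$.

Let $n<N$, $A\in\F_n$, and $\mathbf A=\{y:\theta_{0,y}\omega\in A\}$. Apply Lemma~\ref{l:comp} to $\Phi_{n,N}(\cdot)(0)$ with $f=0$ and $f'=\tilde h_n$. Here $\mu$ is independent of $\F_n$, and $\E\mu'(\mathbf A)=\E[w_n(0)\one_A]$. By~\eqref{sand} and Jensen's inequality, $\E e^{\kappa|\Gamma|}\le4$. The bounds~\eqref{sets} read
$$
\mu'(\mathbf A)\le e^{-a\Gamma}\mu(\one_{\mathbf A}e^{b\tilde h_n})^{1-\eps},\qquad\mu(\one_{\mathbf A}e^{a\tilde h_n})\le e^{a\Gamma}\mu'(\mathbf A)^{1-\eps}.
$$
Two applications of H\"older's inequality to each give
$$
\E[w_n(0)\one_A]\le C\,\Pp(A)^{1-2\eps},\qquad\Pp(A)\le C\,\E[w_n(0)\one_A]^{1-2\eps}.
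$$
Taking for $A$ the level sets of $w_n(0)$, we get $\E w_n(0)^{\pm r}\le C$ with $r=1/(4\eps)$. By Jensen's inequality the same holds for $\bar w_n$. Also, \eqref{sets} gives $p_e(u)\ge p_*(0)^{b/a}e^{-b\osc u}$, so $\E\,\Pi_n(0,e)^{-r}\le C$.

\subsubsection{Decay of the kernel}

We adapt Nash's argument~\cite{Nash}. The case $s=N$ of~\eqref{ind} is trivial, so fix $s<N$. Put $T=N-s+1$, $G_n=G_{s,n}$, and $\delta=1/(8d+24)$. Note that $0\le G_n\le1$ and $G_n$ is supported in $\{|x|\le T\}$.

Let $\Theta$ be the maximum of $w_n(x)^{\pm1}$, $\bar w_n(x)^{-1}$, and $\Pi_n(x,x+e)^{-1}$ over $s\le n<N$, $|x|\le3T$, and $e\in S$. Then $\E\Theta^r\le CT^{d+1}$. We fix $\eps_d$ so small that $\delta(r-2)\ge2d+3$. This gives
\begin{equation}\label{bad}
\E[\Theta^2;\Theta>T^\delta]\le CT^{-d-2}.
\end{equation}

The weighted mass $\M_n=\sum_xw_n(x)G_n(x)$ is an $(\F_n)$-martingale, with $\M_s=w_s(0)$ and $\M_N=\M_{N-1}$. Let $s<n<N$ and $F_z=\Phi_{n,N}(\cdot)(z)$. Then $G_n$ is $\F_{n-1}$-measurable and
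$$
\M_n=\sum_z\E\big[DF_z(h_n)[G_n]\,\big|\,\F_n\big].
$$
By the Hessian bound in Lemma~\ref{l:comp} and Cauchy--Schwarz, the derivative of $\M_n$ with respect to $\omega_n$ in a direction $g$ is at most $\beta b(\sum w_nG_n^2)^{1/2}(\sum w_ng^2)^{1/2}$. Only the weights at sites $|y|\le2T$ enter $\M_n$. So its gradient in $\omega_n$ has norm at most $\beta b\Theta\|G_n\|_2$. From (A1), \eqref{ind}, and~\eqref{bad},
\begin{equation}\label{mass}
\E\M_N^2\le C+C\beta^2(KT^{2\delta}+1)\le CT^{2\delta}.
\end{equation}

Now let $E_n=\E\sum_xw_n(x)G_n(x)^2$. Then $E_n-E_{n+1}=\E\mathcal D_n$, where
$$
\mathcal D_n=\sum_x\bar w_n(x)\big(\Pi_n(G_n^2)-(\Pi_nG_n)^2\big)(x)\ge\Theta^{-3}\|\nabla G_n\|_2^2.
$$
Since $\|G_n\|_1\le\Theta\M_n$, Nash's inequality (A6) gives
$$
\sum_x w_n(x)G_n(x)^2\le C\Theta^4\mathcal D_n^{d/(d+2)}\M_n^{4/(d+2)}.
$$
We use this on $\{\Theta\le T^\delta\}$ and~\eqref{bad} on the complement. By H\"older's inequality,
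$$
E_n\le CT^{4\delta}(E_n-E_{n+1})^{d/(d+2)}(\E\M_N^2)^{2/(d+2)}+C_1T^{-2}.
$$
The sequence $E_n$ is nonincreasing. So either $E_N\le2C_1T^{-2}$, or for all $s\le n<N$,
$$
E_{n+1}^{-2/d}-E_n^{-2/d}\ge c\,T^{-4\delta(d+2)/d}(\E\M_N^2)^{-2/d}.
$$
In the second case, summing over $n$ and using~\eqref{mass} gives $E_N\le CT^{-d/2+(2d+6)\delta}$. As $d\ge3$, in both cases
$$
\E\|G_N\|_2^2=E_N\le C_2T^{-5/4},
$$
with $C_2$ independent of $K$ and $\beta$. The choice $K=\max\{C_2,1\}$ closes the induction.

\subsubsection{Uniform convexity}

For $|\eta|\le1$, let $h+g$ be the solution with data $\eta\cdot x$ at time $0$. Write $g_{n+1}=\Pi_ng_n+B_n$. The field $B_n$ is stationary and $\F_n$-measurable, so
$$
\E g_N(0)-\E\sum_y\Pi_{0,N}(0,y)\,\eta\cdot y=\sum_{n<N}\E[\bar w_n(0)B_n(0)].
$$
Let $O_n$ be the oscillation of $g_n$ on $S$. Then $\E O_n\ge c|\eta|$, and $\E O_n^2\le C$ by~\eqref{ind} for both slopes. By~\eqref{breg} and Cauchy--Schwarz,
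$$
c|\eta|^2\le\E[\bar w_n(0)B_n(0)]\ \E\frac{1+O_n}{\bar w_n(0)\min_e\Pi_n(0,e)}\le C\,\E[\bar w_n(0)B_n(0)].
$$
Add the identities for $\eta$ and $-\eta$, divide by $N$, and let $N\to\infty$. We obtain $v(\eta)+v(-\eta)-2v(0)\ge c|\eta|^2$. \qed

\subsection{Proof of Part 2: Strong noise and low dimension}

Since $\varphi(u)\le\varphi(0)+\max u$, the usual bound on a maximum of Gaussians gives $v\le\varphi(0)+\beta\sqrt{2\log(2d+1)}$. In weak disorder $\E e^{aW_1}\le1$, that is, $v\ge\varphi(0)+a\beta^2/2$. Applied to each $\varphi^\xi$, these two bounds prove the first claim.

If $\mathcal W$ has positive measure, then~\eqref{K} holds at some slope. For large $n$, a nonrandom ball of radius $C\sqrt n$ then has mean $\nu_n$-mass at least $1/2$. By~\eqref{visit} and Cauchy--Schwarz, $\E\|\rho_n\|_2^2\ge cn^{-d/2}$, uniformly in $N$. Since $\Var W_N$ is bounded, \eqref{varlow} forces $d\ge3$. \qed

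\appendix
\section{Some Standard Results}

In (A1)--(A3), $f$ is a Lipschitz function of finitely many independent standard Gaussians.
\begin{enumerate}
\item[(A1)] $\sum_i(\E\partial_if)^2\le\Var f\le\sum_i\E(\partial_if)^2$. Both bounds follow from the Hermite expansion; see~\cite{Cha14}.
\item[(A2)] (Talagrand; see~\cite[Chapter 5]{Cha14}.) With a universal constant $C$,
$$
\Var f\le C\sum_i\frac{\|\partial_if\|_{L^2}^2}{1+\log(\|\partial_if\|_{L^2}/\|\partial_if\|_{L^1})}.
$$
\item[(A3)] (Ehrhard~\cite{Ehr}.) If $f$ is convex, it has the law of $T(Z)$, with $Z$ standard Gaussian and $T$ convex and nondecreasing.
\item[(A4)] (Neveu; see~\cite[Section 3.4]{Kre}.) Let $T$ be a positive contraction of $L^1(\Pp)$. If $\inf_n\E[\one_A\,T^n1]>0$ whenever $\Pp(A)>0$, then $T$ has a strictly positive fixed point.
\item[(A5)] (John--Nirenberg; see~\cite[Chapter 2]{Kaz}.) If a continuous martingale satisfies $\E[(M_N-M_t)^2|\G_t]\le\gamma^2$ for all $t\le N$, then $\E e^{c|M_N-M_0|/\gamma}\le2$ with a universal $c>0$.
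\item[(A6)] (Nash~\cite{Nash}; the Fourier proof applies on $\Z^d$.) For finitely supported $G$, $\|G\|_2^{2+4/d}\le C\|\nabla G\|_2^2\,\|G\|_1^{4/d}$.
\end{enumerate}

\begin{thebibliography}{GIKP05}
\bibitem[BK18]{BK} Y. Bakhtin and K. Khanin. On global solutions of the random Hamilton--Jacobi equations and the KPZ problem. \emph{Nonlinearity} 31, 2018. arXiv:1708.02134.
\bibitem[BKS03]{BKS} I. Benjamini, G. Kalai, and O. Schramm. First passage percolation has sublinear distance variance. \emph{Ann. Probab.} 31, 2003.
\bibitem[Bol89]{Bol} E. Bolthausen. A note on the diffusion of directed polymers in a random environment. \emph{Comm. Math. Phys.} 123, 1989.
\bibitem[Cha14]{Cha14} S. Chatterjee. \emph{Superconcentration and Related Topics}. Springer, 2014.
\bibitem[Cha21]{Cha21} S. Chatterjee. Superconcentration in surface growth. arXiv:2103.09199.
\bibitem[CY06]{CY} F. Comets and N. Yoshida. Directed polymers in random environment are diffusive at weak disorder. \emph{Ann. Probab.} 34, 2006.
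\bibitem[Ehr83]{Ehr} A. Ehrhard. Sym\'etrisation dans l'espace de Gauss. \emph{Math. Scand.} 53, 1983.
\bibitem[GIKP05]{GIKP} D. Gomes, R. Iturriaga, K. Khanin, and P. Padilla. Viscosity limit of stationary distributions for the random forced Burgers equation. \emph{Mosc. Math. J.} 5, 2005.
\bibitem[GL19]{GL} Y. Gu and J. Li. Fluctuations of a nonlinear stochastic heat equation in dimensions three and higher. arXiv:1911.01416.
\bibitem[HKN26a]{HKNa} T. Hurth, K. Khanin, and B. Navarro Lameda. A factorization formula for the partition function in the semi-discrete parabolic Anderson model. arXiv:2605.09377.
\bibitem[HKN26b]{HKNb} T. Hurth, K. Khanin, and B. Navarro Lameda. On global solutions to the semidiscrete stochastic heat equation. arXiv:2605.23222.
\bibitem[IS88]{IS} J. Imbrie and T. Spencer. Diffusion of directed polymers in a random environment. \emph{J. Stat. Phys.} 52, 1988.
\bibitem[Jun23]{Jun} S. Junk. Local limit theorem for directed polymers beyond the $L^2$-phase. Preprint, 2023.
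\bibitem[JL26]{JL} S. Junk and H. Lacoin. Local limit theorem for directed polymers in a random environment in the full weak disorder regime. arXiv:2611.02998.
\bibitem[KV83]{KV} V. Kaimanovich and A. Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.} 11, 1983.
\bibitem[KPZ86]{KPZ} M. Kardar, G. Parisi, and Y.-C. Zhang. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.} 56, 1986.
\bibitem[Kaz94]{Kaz} N. Kazamaki. \emph{Continuous Exponential Martingales and BMO}. Springer, 1994.
\bibitem[Kif97]{Kif} Y. Kifer. The Burgers equation with a random force and a general model for directed polymers in random environments. \emph{Probab. Theory Related Fields} 108, 1997.
\bibitem[Kre85]{Kre} U. Krengel. \emph{Ergodic Theorems}. De Gruyter, 1985.
\bibitem[Nas58]{Nash} J. Nash. Continuity of solutions of parabolic and elliptic equations. \emph{Amer. J. Math.} 80, 1958.
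\bibitem[PV18]{PV} G. Paouris and P. Valettas. A Gaussian small deviation inequality for convex functions. \emph{Ann. Probab.} 46, 2018.
\bibitem[Sin95]{Sin} Ya. G. Sinai. A remark concerning random walks with random potentials. \emph{Fund. Math.} 147, 1995.
\end{thebibliography}

\end{document}
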